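\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\geo}{\partial_\infty}
\newcommand{\Susp}{\operatorname{Susp}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}

\begin{document}

\title[Higher rank without periodic flats]{CAT(0) spaces of higher rank
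without periodic flats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a locally compact CAT(0) space in which every geodesic lies in an
$n$-flat, $n\geq2$, and whose isometry group has full limit set. We prove that
$X$ is a Riemannian symmetric space, a Euclidean building or a metric product,
provided it contains a Morse $n$-flat at bounded distance from an orbit. No
flat is assumed to be periodic, and the group need not be discrete or cocompact.
In particular, the conclusion holds for every cocompact space in which each
geodesic lies in a flat of maximal dimension. The main step attaches a finite
reflection group to a recurrent flat. The Higher Rank Rigidity Conjecture in
general is not proved here.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main results}
A CAT(0) space has \emph{rank at least $n$} if each of its geodesics is
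contained in an $n$-flat. We call it \emph{rigid} if it is a Riemannian
symmetric space, a Euclidean building or a non-trivial metric product.
Ballmann \cite{Ba} and Burns--Spatzier \cite{BS} proved that a Hadamard manifold
of rank at least $2$ with a quotient of finite volume is rigid. The same is
expected of singular spaces.

\begin{conj}[Higher Rank Rigidity]
Let $X$ be a locally compact CAT(0) space and $\Ga$ a group of isometries whose
limit set is all of $\geo X$. If $X$ has rank at least $2$, then it is rigid.
\end{conj}

This is the form used in \cite{St2}, where the action is taken to be geometric.
Ballmann and Buyalo \cite{BaBu} ask only that $X$ be geodesically complete and
that every complete geodesic bound a flat half-plane. Rigidity is known, among
other cases,
\begin{itemize}
\item for Hadamard manifolds satisfying the duality condition \cite{EH};
\item for geometric actions on piecewise smooth $2$-complexes, piecewise
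Euclidean $3$-complexes and cube complexes \cite{BB1,BB2,CS};
\item for geometric actions on spaces without $3$-flats \cite{St3};
\item for spaces of rank at least $n\geq 2$ with $(n-1)$-dimensional Tits boundary
that contain a periodic $n$-flat \cite{St1};
\item for geometric actions on spaces of rank at least $n\geq 2$ that contain a
periodic Morse $n$-flat \cite{St2}.
\end{itemize}

The last two theorems, due to Stadler, apply to general CAT(0) spaces in all
ranks. Both start from a periodic flat. This is a serious restriction, because
producing periodic flats is an instance of Gromov's Flat Closing Problem. We
remove it.

An $n$-flat $F\subset X$ is \emph{Morse} if in no ultralimit of $X$ with base
points on $F$ does the limit of $F$ bound a flat $(n+1)$-dimensional half-space.
This agrees with the notion of Huang--Kleiner--Stadler \cite[Section~11]{HKS}.
For a periodic flat it just says that $F$ bounds no such half-space.

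\begin{introthm}\label{thm_A}
Let $X$ be a locally compact CAT(0) space of rank at least $n\geq2$, and let
$\Ga$ be a group of isometries with limit set $\geo X$. Suppose that $X$
contains a Morse $n$-flat which lies in a bounded neighborhood of a $\Ga$-orbit.
Then $X$ is rigid.
\end{introthm}

In a cocompact space every flat of maximal dimension is Morse. So the periodic
flat can be deleted from \cite[Corollary~B]{St1}:

\begin{introcor}\label{cor_B}
Let $X$ be a locally compact CAT(0) space with cocompact isometry group. If
every geodesic lies in an $n$-flat, $n\geq 2$, and $X$ contains no $(n+1)$-flat,
then $X$ is rigid.
\end{introcor}

Even for a periodic flat, Theorem~\ref{thm_A} goes beyond \cite{St2}, where the
action has to be geometric.

\begin{introcor}\label{cor_C}
Let $X$ be a locally compact CAT(0) space of rank at least $n\geq2$ whose
isometry group has full limit set. If $X$ contains a periodic Morse $n$-flat,
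then $X$ is rigid.
\end{introcor}

Let $r(X)$ be the largest $n$ such that $X$ has rank at least $n$, and let
$m(X)$ be the least positive dimension of a Morse flat in $X$.

\begin{introcor}\label{cor_D}
Let $X$ be an irreducible locally compact CAT(0) space with cocompact isometry
group and $r(X)\geq2$. Then $r(X)\leq m(X)$, with equality if and only if $X$ is
a Riemannian symmetric space or a Euclidean building.
\end{introcor}

We do not prove that equality always holds, so the conjecture remains open. For
cocompact spaces this equality is exactly what is missing. We also do not treat
the weaker half-plane hypothesis of \cite{BaBu}.

The core of the proof is the following substitute for the theorem on regular
points in \cite{St1}.

\begin{introthm}\label{thm_E}
Under the hypotheses of Theorem~\ref{thm_A} there are an $n$-flat $F_0$ and a
finite reflection group acting on $\geo F_0$ with the following properties. The
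interior of each chamber is open in the Tits boundary of $X$, and each chamber
spans a flat cone at every point of $X$.
\end{introthm}

\subsection{Method}
In \cite{St1}, periodicity moves all half-spaces branching off a flat into one
compact set, where local compactness limits their directions. A flat that is
only recurrent might branch in a dense set of directions, each of them rare. To
exclude this we show that the branching hyperplanes, called \emph{walls}, are
permuted by the reflections in them. Infinitely many directions would then force
walls into parts of the flat where there is no branching
(Section~\ref{sec_walls}).

Next we need that asymptotic flats share a whole chamber at infinity. For
manifolds this goes back to the Angle Lemma of Ballmann--Brin--Eberlein
\cite{BBE}, see also \cite{EH}. That argument lets a flat vary continuously with
a geodesic, which is not available when geodesics branch. Instead we study the
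Jacobian of a map built from Busemann functions and show that it can change sign
only across a wall (Section~\ref{sec_chambers}). Section~\ref{sec_rigid} deduces
rigidity. It ends with the recognition theorem of \cite{St1}, which rests on
Lytchak's work \cite{Ly}, and with Leeb's theorem \cite{Le}.

Several other tools are borrowed. Transverse spaces come from \cite{Le}, and our
transport of walls imitates perspectivities in buildings. Lemma~\ref{lem_fold}
adapts arguments of Guralnik--Swenson \cite{GS}, Bennett--Mooney--Spatzier
\cite{BMS} and Ontaneda--Ricks \cite{OR}. Lemma~\ref{lem_bus}(3) is a relative
of the Decomposition Lemma in \cite{OR}.

\section{Preliminaries}

\subsection{CAT(0) spaces}
General references are \cite{BH,KL}. The space $X$ is complete and locally
compact. A \emph{line} is a complete geodesic, and $P(\cdot)$ denotes parallel
sets. We write $Z$ for $\geo X$ with the Tits angle, and $|\cdot,\cdot|$ for
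all distances. Limits of ideal points refer to the cone topology, for which the
Tits angle is lower semicontinuous. If $X$ has rank at least $2$, then it is
geodesically complete and $Z$ is its Tits boundary, a CAT(1) space of diameter
$\pi$. We use the following facts.

\begin{enumerate}
\item[(F1)] Along a ray to $z'$, the slope of a Busemann function of $z$ tends
to $-\cos|z,z'|$.
\item[(F2)] For antipodes $\eta,\xi$, the set
$\Susp(\eta,\xi)=\{z: |\eta,z|+|z,\xi|=\pi\}$ is a spherical suspension whose
equator embeds isometrically into the links of both poles. If $c$ is a line from
$\eta$ to $\xi$, it equals $\geo P(c)$. Two round hemispheres with the same
boundary either form a round sphere, in which case we call them \emph{opposite},
or bound a spherical lune of angle less than $\pi$. See \cite[Lemma~2.1]{St1}.
\item[(F3)] If $\ga_j$ are isometries with $\ga_jx\to p$, $\ga_j^{-1}x\to q$ and
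$\ga_jz\to\bar z$, where $x\in X$ and $p,q,z\in Z$, then
$|\bar z,p|+|z,q|\leq\pi$. This is \cite[Lemma~19]{PS}; its proof does not use
discreteness.
\item[(F4)] If $X$ is geodesically complete, $c$ is a line and
$\xi_j\to c(\infty)$, then there are lines $c_j\to c$ ending in $\xi_j$. (Extend
the rays from $c(-T_j)$ to $\xi_j$, with $T_j\to\infty$ slowly.)
\item[(F5)] A round sphere in $Z$ is the ideal boundary of a flat or the boundary
of a round hemisphere in $Z$ \cite[Proposition~2.1]{Le}.
\end{enumerate}

For $\xi\in Z$ let $\Phi_t$ move each point a distance $t$ towards $\xi$. The
pseudometric $\lim_{t\to\infty}|\Phi_tx,\Phi_ty|$ defines, after completion, a
CAT(0) space $\hat X_\xi$. It is the product of $\R$ with the space of strong
asymptote classes at $\xi$ \cite[Section~2.1]{Le}. The natural map
$\iota:X\to\hat X_\xi$ is $1$-Lipschitz with dense image, and its
$\R$-coordinate is minus a Busemann function of $\xi$. It is isometric on $P(c)$
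for every line $c$ ending in $\xi$.

\subsection{Busemann functions of a flat}
From now on an $n$-flat is an isometric embedding $F:\R^n\to X$, and we use the
same letter for its image. To \emph{re-mark} $F$ is to precompose it with an
isometry of $\R^n$. For $w\neq0$ let $F[w]\in Z$ be the endpoint of the ray
$F(\R_+w)$. Put
\[
b^F_w(x)=\lim_{t\to\infty}\frac{|x,F(tw)|^2-t^2|w|^2}{2t}.
\]
This is $|w|$ times a Busemann function of $F[w]$, and
$b^F_w(F(y))=-\ip wy$. Let $E\subset\R^n$ be a linear subspace and
$0\neq v\in E$. We say that $b^F$ is \emph{differentiable along $E$ at $v$} if
for every $x$ the restriction of $w\mapsto b^F_w(x)$ to $E$ is differentiable at
$v$. If this holds for $E=\R^n$, we call $v$ \emph{smooth} for $F$.

\begin{lem}\label{lem_bus}
Let $F$ be an $n$-flat, $v$ a unit vector and $\iota:X\to\hat X=\hat X_{F[v]}$.
\begin{enumerate}
\item The function $w\mapsto b^F_w(x)$ is convex, and $b^F_w-b^F_{w'}$ is
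$|w-w'|$-Lipschitz.
\item The derivative of $w\mapsto b^F_w(x)$ at $v$ in direction $u$ is
$b^{\iota F}_u(\iota x)$.
\item If $b^F$ is differentiable along $E$ at $v$, then $\hat X$ is the parallel
set $E\times\hat Y$ of $\iota F(E)$, and $P(F(\R v))=P(F(E))$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The function $|x,F(y)|^2-|y|^2$ is convex in $y$ by the CAT(0) inequality.
The Lipschitz bound follows from the first variation formula, since angles at
points of $X$ do not exceed Tits angles.

(2) We may assume that $u$ is a unit vector orthogonal to $v$. The derivative
$\beta(x)$ is $1$-Lipschitz by (1). Along a ray to $F[v]$ the slope of
$b^F_{v+\eps u}$ lies between $-\sqrt{1+\eps^2}$ and $-1$, so $\beta$ is
constant on such rays. Hence $\beta$ is $1$-Lipschitz for the metric of
$\hat X$. As $\beta(F(su))=-s$, we get $\beta\leq b^{\iota F}_u\circ\iota$.
Conversely,
\[b^F_{v+\eps u}\geq b^{\iota F}_{v+\eps u}\circ\iota
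=b^F_v+\eps\, b^{\iota F}_u\circ\iota.\]

(3) By (2), $b^{\iota F}_u+b^{\iota F}_{-u}=0$ on $\hat X$ for all $u\in E$,
which gives the splitting. The parallel set $P(F(\R v))$ embeds into $\hat X$ as
a closed convex subset containing an $E$-fiber, so it is a union of $E$-fibers.
\end{proof}

The derivatives in (2) are Lipschitz in $x$, and $X$ is separable. Therefore,
for each $E$, the hypothesis of (3) holds at almost every $v\in E$.

Flats $F,G$ \emph{agree} on a cone $K\subset\R^n$ if $b^F_w=b^G_w$ for all
$w\in K$. Suppose $K$ is convex and merely $F[w]=G[w]$ on $K$. Then $b^F_w-b^G_w$
is constant in $x$. Evaluating at $F(0)$ and $G(0)$ shows that it is concave and
convex in $w$. So the flats agree on $K$ after re-marking one of them by a
translation. If $F,G$ agree on a convex cone $K\ni v$, then by
Lemma~\ref{lem_bus}(2) the flats $\iota F,\iota G$ agree on the tangent cone of
$K$ at $v$.

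A \emph{retraction of $(F,v)$} is a $1$-Lipschitz map $r:X\to\R^n$ with
$r\circ F=\id$ and $\ip rv=-b^F_v$. Then $b^F_w\geq-\ip rw$ for all $w$, so
$-r(x)$ is a subgradient of $w\mapsto b^F_w(x)$ at $v$. For smooth $v$ there is
thus exactly one retraction $r_v$, namely the projection
$X\to\hat X=\R^n\times\hat Y\to\R^n$.

\section{Morse flats and retractions}
For the rest of the paper the hypotheses of Theorem~\ref{thm_A} are in force.

\subsection{A recurrent flat}

\begin{lem}\label{lem_rec}
There are an $n$-flat $F_0$ bounding no flat half-space and a set $V=-V$ of unit
vectors of full measure with the following property. Every $v\in V$ is smooth
for $F_0$, and there are $t_j\to\infty$ and $\ga_j\in\Ga$ with
$\ga_jF_0(\cdot+t_jv)\to F_0$.
\end{lem}

\begin{proof}
Let $F$ be the given Morse flat and $M$ the closure of the set of flats
$\ga F(\cdot+y)$. No member of $M$ bounds a flat half-space. The quotient of $M$
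by the closure of $\Ga$ in $\Isom(X)$ is compact and metrizable, and $\R^n$ acts
on it by translating the argument. Choose an invariant probability measure. For
each $v$, almost every point is recurrent under the flow in direction $v$. Now
apply Fubini's theorem.
\end{proof}

We fix $F_0$ and $V$, and call $(\ga_j)$ a \emph{return sequence} for $v$. We
identify $S=\geo F_0$ with the unit sphere of $\R^n$, and let $A(z)$ be the set
of antipodes of $z\in Z$ in $S$. We have $P(F_0)=F_0\times Y_0$ with $Y_0$
compact. Put $\rho=\diam Y_0+1$. If $v$ is smooth for $F_0$, then
$P(F_0(\R v))=F_0\times Y_0$ by Lemma~\ref{lem_bus}(3), and $F_0$ is the only
$n$-flat containing $F_0(\R v)$.

\begin{lem}\label{lem_fold}
Let $z\in Z$ and $v\in V$, with return sequence $(\ga_j)$.
\begin{enumerate}
\item Every accumulation point $\bar z$ of $\ga_jz$ lies in $S$, and
$|\bar z,v|=|z,v|$.
\item $A(z)\neq\emptyset$, and $|z,w|=\pi-|A(z),w|$ for all $w\in S$.
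\item $z$ is a limit of $\Ga$-translates of a point of $S$, and $\Ga V$ is dense
in $\geo X$.
\item $\hat X_v=\R^n\times\hat Y$ with $\hat Y$ bounded. Hence, if $G$ is an
$n$-flat asymptotic to $v$, then $r_v\circ G$ is an isometry, $G$ lies in no
$(n+1)$-flat, and $\geo P(c)=\geo G$ for every line $c\subset G$ ending in $v$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\ga_jw\to w$ for $w\in S$, and $\ga_j^{-1}x\to v$, $\ga_jx\to-v$
for $x\in X$. Semicontinuity gives $|\bar z,v|\leq|z,v|$, and (F3) gives
$|\bar z,-v|\leq\pi-|z,v|$. So both are equalities and
$\bar z\in\Susp(-v,v)=S$.

(2) By semicontinuity $-\bar z\in A(z)$, and $|z,v|=\pi-|-\bar z,v|$. Together
with the triangle inequality this proves the formula on $V$, hence on $S$.

(3) Choose $\ga'_j\in\Ga$ with $\ga'_jx\to z$ and $(\ga'_j)^{-1}x\to q$, and let
$a\in A(q)$. By (F3), for $w\in S$ all accumulation points of $\ga'_jw$ lie
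within $|w,a|$ of $z$. Take $w=a$, or $w\in V$ close to $a$.

(4) The $\ga_j$-translates of a ray to $v$ subconverge to a line in
$F_0\times Y_0$. So every point of $\iota X$ is within $\diam Y_0$ of
$\iota F_0$.
\end{proof}

\subsection{Full retractions}
Let $\cF$ be the closure of the set of $n$-flats that lie in no $(n+1)$-flat. It
is invariant under $\Ga$ and under re-marking. It contains every $n$-flat
asymptotic to a point of $\Ga V$.

\begin{dfn}
A retraction $r$ of $(F,v)$ is \emph{full} if every line ending in $F[v]$ lies in
a flat $G\in\cF$ with $r\circ G=\id$.
\end{dfn}

\begin{prop}\label{prop_full}
Let $F\in\cF$ and let $v$ be a unit vector. If $v$ is smooth, then $r_v$ is
full. In general, for each $u\in\R^n$ there is a full retraction $r$ of $(F,v)$
with $\ip ru=-b^{\iota F}_u\circ\iota$.
\end{prop}

\begin{proof}
If $(F_j,v_j)\to(F,v)$, then full retractions of $(F_j,v_j)$ subconverge to a
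full retraction of $(F,v)$, by (F4). So the pairs admitting a full retraction
form a closed set. It contains all pairs with $F[v]\in\Ga V$, by
Lemma~\ref{lem_fold}(4) and because every line lies in an $n$-flat.

Suppose $F$ lies in no $(n+1)$-flat and $v$ is smooth. By
Lemma~\ref{lem_bus}(3), $F$ is the only $n$-flat containing $F(\R v)$.
Approximate this line by lines ending in $\Ga V$, and choose $n$-flats through
them. Suitably marked, these converge to $F$. So $(F,v)$ has a full retraction.
By density, so does every pair with $F\in\cF$.

This proves the first claim. For the second, take a limit of $r_{v_k}$ for
smooth $v_k$ approaching $v$ from the direction $u$. Limits of gradients along
such a sequence lie in the face of the subdifferential exposed by $u$
\cite[Theorem~24.6]{Ro}, and Lemma~\ref{lem_bus}(2) applies.
\end{proof}

\begin{cor}\label{cor_end}
Let $F\in\cF$, and let $b^F$ be differentiable along a linear hyperplane $H_0$ at
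a unit vector $v\in H_0$. Write $\hat X_{F[v]}=H_0\times\hat Y$ and
$\iota F=H_0\times L$. Let $\zeta$ be an end of the line $L$. Then every line
ending in $F[v]$ lies in a flat $G\in\cF$ with $\iota G=H_0\times L'$, where
$L'$ ends in $\zeta$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop_full} to the unit normal $u$ of $H_0$ pointing to
$\zeta$. The $H_0$-component of $r$ is the projection to $H_0$, by
differentiability. So $r\circ G=\id$ implies $\iota G=H_0\times L'$, and a
Busemann function of $\zeta$ decreases at unit speed along $L'$.
\end{proof}

\section{Walls}\label{sec_walls}

\subsection{Triangles of flats}
For an affine hyperplane $H\subset\R^n$, let $s_H$ be the reflection in $H$. Let
$H_0$ be the parallel linear hyperplane, and $H^\pm$ the closed half-spaces
bounded by $H_0$.

\begin{dfn}
Flats $F,F_+,F_-$ form an \emph{$H$-triangle} if $F_\pm$ agrees with $F$ on
$H^\pm$, and $F_+$ agrees with $F_-\circ s_H$ on $H^-$. We call $H$ a \emph{wall}
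of $F\in\cF$, and $H_0$ a \emph{wall direction}, if there is such a triangle
with $F_\pm\in\cF$.
\end{dfn}

The flats of a triangle lie in $P(F(H_0))=H_0\times Y$. They have the form
$H_0\times L$ and $H_0\times L_\pm$, where $L$ joins ideal points $\zeta^-$ and
$\zeta^+$ of $Y$, and $L_\pm$ joins $\zeta^\pm$ to a third ideal point $\zeta'$.
Conversely, any three such flats form an $H$-triangle for some $H$ parallel to
$H_0$, once $F_\pm$ are suitably marked.

Walls can be recognized in a transverse space.

\begin{lem}\label{lem_lift}
Let $F,F_\pm\in\cF$ with $F_\pm[v]=F[v]$, where $b^F$ is differentiable along
$H_0$ at the unit vector $v\in H_0$. If $\iota F,\iota F_+,\iota F_-$ form an
$H$-triangle in $\hat X_{F[v]}$, then $H$ is a wall of $F$.
\end{lem}

\begin{proof}
Write $\hat X_{F[v]}=H_0\times\hat Y$ and $P=P(F(\R v))=H_0\times Y$, where we
regard $Y$ as a closed convex subset of $\hat Y$. The triangle gives ideal points
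$\zeta^\pm,\zeta'$ and lines $L_\pm$ in $\hat Y$. By Lemma~\ref{lem_bus}(2),
$b^{F_+}$ is also differentiable along $H_0$ at $v$. So Corollary~\ref{cor_end},
applied to $F_+$, shows that $Y$ contains a ray to $\zeta'$.

Let $y_k\to\zeta'$ along this ray. By Corollary~\ref{cor_end} there are flats of
$\cF$ of the form $H_0\times L^\pm_k$, where $L^\pm_k\subset Y$ passes through
$y_k$ and ends in $\zeta^\pm$. The rays from $y_k$ to $\zeta^\pm$ stay uniformly
close to $L_\pm$. So these flats subconverge to flats $G_\pm\in\cF$ in $P$ with
$\iota G_\pm$ parallel to $\iota F_\pm$. Mark $G_\pm$ so that $\iota G_\pm$ and
$\iota F_\pm$ agree on $\R^n$. Then $\iota F,\iota G_+,\iota G_-$ form an
$H$-triangle inside $\iota P$. Since $\iota$ is isometric on the convex set $P$,
so do $F,G_+,G_-$.
\end{proof}

\begin{cor}\label{cor_transport}
Let $F,G\in\cF$ agree on an open cone containing a non-zero vector of $H_0$. If
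$H$ is a wall of $F$, then it is a wall of $G$.
\end{cor}

\begin{proof}
Choose a unit vector $v\in H_0$ in the cone at which $b^G$ is differentiable
along $H_0$. An $H$-triangle $F,F_+,F_-$ maps to an $H$-triangle in
$\hat X_{F[v]}$, and $\iota G$ agrees with $\iota F$ on $\R^n$. Apply
Lemma~\ref{lem_lift} to $G,F_+,F_-$.
\end{proof}

\begin{cor}\label{cor_reflect}
Let $H,K$ be walls of $F\in\cF$. Then $s_H(K)$ is a wall of $F$, provided that
$K$ is not parallel to $H$, or that some wall is neither parallel nor
perpendicular to $H$.
\end{cor}

\begin{proof}
Let $F,F_+,F_-$ be an $H$-triangle. If $K$ is not parallel to $H$, then $K_0$ and
$s_H(K)_0$ meet the interiors of both $H^+$ and $H^-$. By
Corollary~\ref{cor_transport}, $K$ is a wall of $F_+$, hence of $F_-\circ s_H$.
So $s_H(K)$ is a wall of $F_-$, hence of $F$.

If $K$ is parallel to $H$ and the wall $M$ is neither parallel nor perpendicular
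to $H$, then $s_H(K)=s_{s_H(M)}\,s_H\,s_M(K)$. Each of the three reflections is
applied to a wall not parallel to its mirror.
\end{proof}

\subsection{Finiteness of wall directions}
Let $G$ be an $n$-flat and $w$ a unit vector. We call $(G,w)$ \emph{narrow} if
\[P(G(\R w))\cap B_{10\rho}(G(0))\subset N_\rho(G).\]
Suppose $(G_j,w_j)\to(G,w)$ and $G(\R w)$ is parallel to a line of $F_0$ with
smooth direction. Then $G$ is parallel to $F_0$, and the parallel sets of
$G_j(\R w_j)$ accumulate only inside $F_0\times Y_0$. So $(G_j,w_j)$ is narrow
for large $j$.

Let $(G,w)$ be narrow and $w\in H_0$. Write $P(G(H_0))=H_0\times Y$ and
$G=H_0\times L$, with $L(0)$ corresponding to $G(0)$. Until time $9\rho$, every
ray in $Y$ from $L(0)$ stays $\rho$-close to one of the two halves of $L$. We
call the ray and its endpoint \emph{positive} or \emph{negative} accordingly. For
$|m|\leq3\rho$, the sphere of radius $2\rho$ about $L(m)$ is the disjoint union
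of two closed sets, which project to the two sides of $L(m)$ in $L$. Radial
projection to this sphere sends far points of positive rays to one set and far
points of negative rays to the other. Consequently:
\begin{enumerate}
\item[(N)] Every geodesic in $Y$ from a far point of a negative ray to a far
point of a positive ray meets $\bar B_{2\rho}(L(m))$. The ideal endpoints of the
rays are allowed as far points.
\end{enumerate}

\begin{lem}\label{lem_narrow}
If $G\in\cF$ and $(G,w)$ is narrow, then no wall of $G$ contains $\R w$.
\end{lem}

\begin{proof}
Suppose $H=H_0$ is such a wall, with lines $L,L_\pm$ and ideal points
$\zeta^\pm,\zeta'$. By symmetry we may assume that $\zeta'$ is negative. By the
definition of an $H$-triangle, there are Busemann functions $b^\pm,b'$ of
$\zeta^\pm,\zeta'$ with
\[b^\pm(L(t))=b^\pm(L_\pm(t))=\mp t,\qquad b'(L_\pm(t))=\pm t.\]
The sum $b'+b^-$ vanishes on $L_-$, so it is non-negative on $Y$. Thus
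$b'(L(-3\rho))\geq3\rho$. On the other hand, by (N) some point $L_+(t)$ is within
$2\rho$ of $L(-3\rho)$. Evaluating $b^+$ gives $t\leq-\rho$, so
$b'(L(-3\rho))\leq\rho$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem_group}
Let $\cW$ be a set of affine hyperplanes in $\R^n$ that is invariant under the
reflections in its members and has infinitely many directions. Then for every
unit vector $v$, some limit of members of $\cW$ is parallel to $v$.
\end{lem}

\begin{proof}
We may assume that $\cW$ is closed. Two members at a small angle $\eps>0$
generate members through their intersection whose normals are $\eps$-dense in a
great circle. One of these normals is $\eps$-close to $v^\perp$. So it suffices
to find pairs of members with positive angles tending to $0$ whose intersections
meet a fixed ball.

Let $E$ be the largest linear subspace whose translations preserve $\cW$. It is
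invariant under the linear parts of the reflections, so each normal lies in $E$
or in $E^\perp$. Members with normal in $E$ can be translated to pass through
$0$. If they have infinitely many directions, we are done.

Otherwise the members with normal in $E^\perp$ have infinitely many directions.
They are invariant under their own reflections. A locally finite arrangement
with this property has only finitely many directions \cite[Section~10.1]{AB}.
Hence there are distinct members $H_j\to H$ with normals in $E^\perp$. If
infinitely many of the sets $H_j\cap H$ meet a fixed ball, we are done. If not,
suitable powers of $s_{H_j}s_H$ converge to any prescribed translation
perpendicular to $H$. Then the normal of $H$ lies in $E$, which is impossible.
\end{proof}

\begin{prop}\label{prop_finite}
Let $F$ be an $n$-flat with $F[v]=v\in V$. Then $F$ has only finitely many wall
directions, and none of them contains $v$.
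\end{prop}

\begin{proof}
We claim that no limit $H$ of walls of $F$ is parallel to $v$. Otherwise let
$y\in H$, and let $t_j,\ga_j$ be as in Lemma~\ref{lem_rec}. For each $j$ some
wall contains a point $y_j$ within $1/j$ of $y+t_jv$ and is parallel to a unit
vector $w_j$ within $1/j$ of $v$. The flats $G_j=\ga_jF(\cdot+y_j)$ subconverge
to a flat $G$ with $G(\R v)$ parallel to $F_0(\R v)$. So $(G_j,w_j)$ is narrow
for some $j$, contrary to Lemma~\ref{lem_narrow}.

At most $n$ wall directions are perpendicular to all others. Discard the walls
with these directions. The remaining walls are invariant under their reflections
by Corollary~\ref{cor_reflect}. By the claim and Lemma~\ref{lem_group} they have
finitely many directions.
\end{proof}

\section{Chambers}\label{sec_chambers}

\subsection{No folding away from walls}
The next proposition replaces the Angle Lemma.

\begin{prop}\label{prop_angle}
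Let $F\in\cF$, and let $u$ be a unit vector with a neighborhood that meets no
wall direction of $F$. Suppose that $F[u]$ is antipodal to $a\in V$. Then
$\Susp(a,F[u])$ is the ideal boundary of an $n$-flat, and it contains $F[w]$ for
all $w$ near $u$.
\end{prop}

\begin{proof}
Let $(\ga_j)$ be a return sequence for $a$, and put $F_j=\ga_jF$. By
Lemma~\ref{lem_fold}(1), after passing to a subsequence, $F_j[w]\to T(w)\in S$
for all unit vectors $w$. The map $T$ is $1$-Lipschitz and satisfies
\begin{equation}\label{eq_T}
|T(w),a|=|F[w],a|.
\end{equation}
In particular $T(u)=-a$. Extend $T$ homogeneously to a $1$-Lipschitz map of
$\R^n$.

Let $e_1,\dots,e_n$ be the standard basis, and define $\psi_j:\R^n\to\R^n$ by
\[\ip{\psi_j(w)}{e_i}=b^{F_j}_w(F_0(0))-b^{F_j}_w(F_0(e_i)).\]
The maps $\psi_j$ are uniformly Lipschitz and converge to $T$. For $r:X\to\R^n$
let $M(r)$ be the matrix with rows $r(F_0(e_i))-r(F_0(0))$. If $w$ is smooth for
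$F$, then $D\psi_j(w)=M(r)$, where $r$ is the retraction of $(F_j,w)$. This
retraction is full.

We record the following observation. Let $w_j\to w$ be unit vectors such that
$T(w)$ is smooth for $F_0$, and let $r_j$ be full retractions of $(F_j,w_j)$. By
(F4) there are lines $c_j\to F_0(\R\, T(w))$ ending in $F_j[w_j]$. They lie in
flats $G_j\in\cF$ with $G_j(0)=c_j(0)$ such that $r_j\circ G_j$ is a
translation. Only $F_0$ contains the limit line. So every subsequence has a
further subsequence along which
\begin{equation}\label{eq_conv}
G_j\to F_0\circ g\quad\text{and}\quad M(r_j)\to g\quad\text{for some }g\in O(n).
\end{equation}

\emph{Step 1. There is an open round cone $U$ about $u$ such that, for all large
$j$, we have $|\det D\psi_j|\geq1/2$ at the smooth points of $U$, and
$\det D\psi_j$ has constant sign almost everywhere on $U$.}

The lower bound follows from \eqref{eq_conv}, since $-a$ is smooth. Suppose the
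claim about the sign fails. Then, along a subsequence, there are spherical caps
$U_j$ shrinking to $u$ on which both signs occur with positive measure. We will
find a wall direction of $F$ meeting $U_j$.

By Federer's criterion \cite[4.5.11]{Fe}, the points of $U_j$ at which both signs
have positive upper density form a set of positive $(n-2)$-dimensional Hausdorff
measure. The set where the subdifferential of a convex function on $\R^n$ has
dimension at least $2$ has zero $(n-1)$-dimensional measure \cite{AK}. We apply
this to the homogeneous function $\sum_i\eps_ib^{F_j}_w(x_i)$, with $(x_i)$ dense
in $X$ and $\eps_i>0$ small. We obtain a point $w_j\in U_j$ at which both signs
have positive upper density, and a unit vector $\nu_j\perp w_j$ parallel to the
subdifferentials at $w_j$ of all functions $w\mapsto b^{F_j}_w(x)$. In
particular, $b^{F_j}$ is differentiable along $\nu_j^\perp$ at $w_j$.

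Each sign is attained along a sequence of smooth points approaching $w_j$ from a
direction transversal to $\nu_j^\perp$. Along such a sequence the gradients
converge to an endpoint of the subdifferential. So the retractions converge to
one of two full retractions $r_j^\pm$ of $(F_j,w_j)$. These have the same
$\nu_j^\perp$-component and satisfy
\[\ip{r_j^\pm}{\pm\nu_j}=-b^{\iota F_j}_{\pm\nu_j}\circ\iota.\]
Hence $\det M(r_j^+)$ and $\det M(r_j^-)$ have opposite signs.

Apply \eqref{eq_conv} to both retractions, using the same lines $c_j$. We get
flats $G_j^\pm\to F_0\circ g^\pm$ which coincide on $\nu_j^\perp$, and we may
assume $\nu_j\to\nu$. Since $g^+$ and $g^-$ coincide on $\nu^\perp$ and have
opposite determinants, $g^+\nu=-g^-\nu$.

Fix a large $j$, and put $H_0=\nu_j^\perp$. Write $P(c_j)=H_0\times Y$ and
$G_j^\pm=H_0\times L^\pm$, with both lines oriented by $\nu_j$. The points
$\zeta^+=L^+(\infty)$ and $\zeta^-=L^-(-\infty)$ are the two ends of the line in
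$\hat Y$ determined by $\iota F_j$. The pair $(G_j^+,w_j)$ is narrow. With
respect to $L^+$, both $\zeta^+$ and $\zeta^-$ are positive, because
$g^+\nu=-g^-\nu$, whereas $\zeta'=L^+(-\infty)$ is negative.

By Corollary~\ref{cor_end} there are flats $H_0\times L_k$ in $\cF$ such that
$L_k$ passes through $L^+(-k)$ and ends in $\zeta^-$. By (N) they meet a fixed
ball. So they subconverge to a flat $H_0\times L'$ in $\cF$, where $L'$ joins
$\zeta'$ to $\zeta^-$. The images of $F_j$, $G_j^+$ and this flat form a triangle
in $\hat X_{F_j[w_j]}$. By Lemma~\ref{lem_lift}, $H_0$ is a wall direction of
$F_j$, hence of $F$. It contains $w_j$, which is impossible for large $j$.

\emph{Step 2. The map $T$ is isometric on $U$.}

We may assume that the sign in Step~1 does not depend on $j$. Jacobians of
uniformly Lipschitz maps are weakly continuous, so $|\det DT|\geq1/2$ almost
everywhere on $U$. By the area formula, $T(w)$ is then smooth for $F_0$ for
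almost every $w\in U$. At such points $|\det D\psi_j|\to1$ by \eqref{eq_conv}.
Thus $\det DT$ is almost everywhere equal to $1$, or almost everywhere equal to
$-1$. Since $T$ is $1$-Lipschitz, $DT$ lies almost everywhere in one component of
$O(n)$. A Lipschitz map on a domain with this property is the restriction of an
isometry, by Reshetnyak's form of Liouville's theorem \cite{Re}.

\emph{Step 3. Conclusion.}

By Step~2 and \eqref{eq_T}, $|F[w],a|=\pi-|w,u|$ for unit vectors $w\in U$. So by
(F2), $\Susp(a,F[u])$ contains a round $(n-1)$-sphere $\sigma$ through $a$ and
all these points $F[w]$. Suppose $\sigma$ bounds a round hemisphere, with center
$\zeta$. An accumulation point of $\ga_j\zeta$ lies in $S$ and has distance
$\pi/2$ from $a$, hence from $-a$. It also has distance at most $\pi/2$ from
every point of the neighborhood $T(U)\cap S$ of $-a$. This is impossible. By
(F5), $\sigma$ bounds an $n$-flat, and $\sigma=\Susp(a,F[u])$ by
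Lemma~\ref{lem_fold}(4).
\end{proof}

\subsection{Asymptotic flats share a chamber}
By Proposition~\ref{prop_finite} and Corollary~\ref{cor_reflect}, the wall
directions of $F_0$ are the mirrors of a finite reflection group $W\subset O(n)$.
A \emph{chamber} of $S$ is the closure of a component of their complement in $S$.
Every $v\in V$ is an interior point of a chamber.

\begin{prop}\label{prop_chamber}
Let $v\in V$ lie in the chamber $C$. Every $n$-flat $F$ asymptotic to $v$ can be
marked so as to agree with $F_0$ on $C$.
\end{prop}

\begin{proof}
Mark $F$ so that $F[v]=v$. Propositions~\ref{prop_finite} and~\ref{prop_angle},
the latter with $a=-v$, show that $F[w]\in\Susp(-v,v)=S$ for $w$ near $v$. After
re-marking, $F$ agrees with $F_0$ on the closed convex set
$Q=\{w\in S:F[w]=w\}$, and $Q$ is a neighborhood of $v$ in $S$.

Suppose $C\not\subset Q$. Then the interior of $C$ contains a boundary point $w$
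of $Q$ with a unique supporting hyperplane $H_0$. Choose $v'\in V$ in the
interior of $Q$ such that $a=s_{H_0}(v')$ lies in $V$ and $-v'$ lies in no wall
direction of $F$. Put $z=F[-v']$.

Since $\Susp(z,v')=\geo F$, the set $Q$ consists exactly of the points $p\in S$
with $|z,p|=\pi-|v',p|$. By Lemma~\ref{lem_fold}(2), it is therefore the Voronoi
cell of $v'$ with respect to $A(z)$. In particular $v'$ is isolated in $A(z)$. So
the boundary point $w$ has a second nearest point in $A(z)$. The bisector of any
such point and $v'$ supports $Q$ at $w$. Hence $a\in A(z)$, and $v'$ and $a$ are
the only points of $A(z)$ nearest to $w$.

By Proposition~\ref{prop_angle}, $\Susp(z,a)$ bounds an $n$-flat $G$. By the
first paragraph, $\geo G$ contains a neighborhood of $a$ in $S$. So $a$ is
isolated in $A(z)$ as well. Thus $H_0$ cuts a small ball about $w$ in $S$ into
two halves, one contained in $\geo F$ and the other in $\geo G$. The geodesics
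from $z$ to the points of $H_0\cap S$ near $w$ lie in $\geo F\cap\geo G$. They
cover the remaining halves of small balls about $w$ in both spheres.

Choose $w'\in H_0\cap S$ near $w$ such that $b^{F_0}$ is differentiable along
$H_0$ at $w'$. By what we have just seen, suitable markings of $\iota F_0$,
$\iota F$ and $\iota G$ form a triangle in $\hat X_{w'}$. By
Lemma~\ref{lem_lift}, $H_0$ is a wall direction of $F_0$. But it meets the
interior of $C$, a contradiction.
\end{proof}

\begin{cor}\label{cor_linear}
Let $C$ be a chamber of $S$ and $x\in X$. Then $C$ spans a flat cone at $x$, and
$b^{F_0}_w(x)=-\ip{r_v(x)}w$ for all $w\in C$ and $v\in V\cap C$. Moreover, the
interior of $C$ is open in $Z$.
\end{cor}

\begin{proof}
The ray from $x$ to $v$ lies in an $n$-flat, so Proposition~\ref{prop_chamber}
gives the first two claims. By (F1), for every $z\in Z$ the function
$\cos|z,\cdot|$ on a chamber of $S$ is the restriction of a linear function of
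norm at most $1$.

Let $v\in V\cap C$ and let $z\in Z$ satisfy $|z,v|<|v,\partial C|$. Choose
$a\in A(z)$ with $|a,v|=\pi-|z,v|$. Then $a$ lies in the chamber $-C$, where the
linear function must be $-\ip a\cdot$. Hence $|z,-v|=|a,v|=\pi-|z,v|$, and
$z\in\Susp(-v,v)=S$. Since $V$ is dense, the last claim follows.
\end{proof}

This proves Theorem~\ref{thm_E}.

\section{Rigidity}\label{sec_rigid}

If $W$ fixes a unit vector $u$, then $\pm u$ lie in one chamber. By
Corollary~\ref{cor_linear}, $b^{F_0}_u+b^{F_0}_{-u}=0$, so $X$ splits off a line
and is rigid. From now on we assume that $W$ fixes no unit vector. Then $S$ is a
Coxeter complex whose chambers are simplices. Their faces of codimension one are
called \emph{panels}.

\subsection{Apartments}
A \emph{chamber of $Z$} is the image of a pointwise limit of maps $\ga_j|_C$,
where $\ga_j\in\Ga$ and $C$ is a chamber of $S$. By Lemma~\ref{lem_fold}(3) these
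cover $Z$. The first two claims of Corollary~\ref{cor_linear} pass to limits. So
every chamber $\Delta$ is a spherical simplex, and by (F1):
\begin{enumerate}
\item[(L)] For every $z\in Z$, the function $\cos|z,\cdot|$ on $\Delta$ is linear
of norm at most $1$. In particular, if $z$ is antipodal to $a\in\Delta$, then
$\Delta\subset\Susp(a,z)$.
\end{enumerate}

For a chamber $D\subset S$ define $R_D(z)\in\R^n$ by
\[\cos|z,w|=\ip{R_D(z)}w\qquad(w\in D).\]
By Lemma~\ref{lem_fold}(2), $-R_D(z)\in A(z)$, and every $a\in A(z)\cap D$ equals
$-R_D(z)$. The vector $R_D(z)$ is the asymptotic velocity of $r_v$ along a ray to
$z$, for $v\in V\cap D$. So $R_D:Z\to S$ is a $1$-Lipschitz retraction. On every
chamber it is linear by (L), hence isometric.

If $D,D'$ share a panel, then $R_D(z)$ and $R_{D'}(z)$ are unit vectors with the
same projection to its mirror. So they are equal or mirror images. Thus the orbit
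$\delta(z)=W R_D(z)\in S/W$ does not depend on $D$. The map $\delta$ is continuous
for the cone topology: if $z_j\to z$ and $a\in A(z)$, then $|z_j,a|\to\pi$, so
$|A(z_j),a|\to0$. We call $z$ \emph{regular} if $R_D(z)$ lies on no mirror.

\begin{lem}\label{lem_type}
The map $R_D$ sends every chamber $\Delta$ of $Z$ onto a chamber of $S$.
\end{lem}

\begin{proof}
It suffices to show that $\delta$ maps $\Delta$ isometrically onto $S/W$. By
continuity we may assume $\Delta=\ga C$. If the claim fails, then some interior
point $z$ of $\Delta$ has an antipode $a\in S$ in the interior of a panel. Let
$D_1,D_2\subset S$ be the chambers containing $a$. Then
$R_{D_1}(z)=R_{D_2}(z)=-a$.

Consider the points $z'\in\Delta$ near $z$ for which $a'=-R_{D_1}(z')$ lies in
the interior of $D_2$. They form a non-empty open subset of $\Delta$. Since
$a'\in A(z')\cap D_2$, we have $R_{D_2}(z')=R_{D_1}(z')$ for all of them. Choose
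one with $a'\in V$. By Proposition~\ref{prop_angle} applied to $\ga F_0$, the set
$\Susp(a',z')$ bounds a flat $G\in\cF$. It contains $D_1\cup D_2$, and by (L) it
contains $\Delta$.

So $\geo G$ shares a neighborhood of $a$ with $S$, and it shares a neighborhood
of the opposite point $z$ with $\ga S$. By Corollary~\ref{cor_transport}, the
wall direction of $F_0$ through $a$ yields one of $G$ through $a$ and $z$. This
in turn yields one of $\ga F_0$ through $z$. But $z$ is an interior point of
$\ga C$.
\end{proof}

An \emph{apartment} is a set $\Susp(\eta,\xi)$, where $\eta$ is an interior point
of a chamber $D\subset S$ and $\xi$ is an antipode of $\eta$.

\begin{lem}\label{lem_apt}
Such an apartment is mapped isometrically onto $S$ by $R_D$, and the preimages of
chambers are chambers. Every regular point lies in exactly one chamber, and every
chamber lies in an apartment.
\end{lem}

\begin{proof}
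By Corollary~\ref{cor_linear} the link of $\eta$ is a round $(n-2)$-sphere, and
$D\subset\Susp(\eta,\xi)$ by (L). So the apartment is a round sphere by (F2). The
map $R_D$ preserves distances to points of $D$, so it maps this sphere
isometrically onto $S$, and $R_D(\xi)=-\eta$.

Let $w$ be a regular point of the apartment and $\Delta$ any chamber containing
it. For $p\in\Delta$ we have $\cos|p,\xi|\leq\ip{R_D(p)}{-\eta}$, with equality at
the interior point $w$. Both sides are linear in $p$, so equality holds on
$\Delta$. Since also $|p,\eta|=|R_D(p),\eta|$, the chamber $\Delta$ lies in the
apartment. By Lemma~\ref{lem_type} it is the preimage of the chamber containing
$R_D(w)$. Finally, every regular point $\xi$ has a regular antipode $\eta\in S$,
so it lies in an apartment.
\end{proof}

\subsection{The reducible case}

\begin{prop}\label{prop_red}
If $W$ is reducible, then $X$ splits as a non-trivial product.
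\end{prop}

\begin{proof}
Let $W=W_1\times W_2$ act on $\R^n=E_1\oplus E_2$, and put
$Z_i=\{z:\delta(z)\subset E_i\}$. Every chamber is the join of a face in $Z_1$
and a face in $Z_2$. We claim that $|z_1,z_2|=\pi/2$ for all $z_i\in Z_i$.

Choose an apartment containing a chamber $\Delta\ni z_1$ and a chamber
$D\subset S$, and identify it with $S$ by $R_D$. On each of its chambers,
$\cos|z_2,\cdot|$ is represented by a vector of norm at most $1$. On crossing a
mirror this vector changes by a multiple of the normal. On $D$ it is a unit
vector in $E_2$. Walk from $D$ to $\Delta$, crossing first mirrors of $W_1$ and
then mirrors of $W_2$. In the first stage the $E_2$-component keeps norm $1$, so
the $E_1$-component stays zero. In the second stage the $E_1$-component does not
change. This proves the claim.

Write points $z,z'$ in their chambers as $z=\cos\theta\, z_1+\sin\theta\, z_2$ and
$z'=\cos\theta' z'_1+\sin\theta' z'_2$. Applying (L) in both variables gives
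\[\cos|z,z'|=\cos\theta\cos\theta'\cos|z_1,z'_1|
+\sin\theta\sin\theta'\cos|z_2,z_2'|.\]
So $Z$ embeds isometrically into the spherical join of $Z_1$ and $Z_2$. The
embedding is onto, because $Z$ contains a geodesic from each point of $Z_1$ to
each point of $Z_2$. As $X$ is geodesically complete, it splits
\cite[Proposition~2.3.7]{KL}.
\end{proof}

\subsection{The irreducible case}
We first show that geodesics can branch at every panel.

\begin{lem}\label{lem_thick}
Let $\Delta_1,\Delta_2$ be adjacent chambers of an apartment, and let $m$ be an
interior point of their common panel. Then some round $(n-1)$-sphere in $Z$
contains $\Delta_1$ and misses the interior of $\Delta_2$.
\end{lem}

\begin{proof}
Let $a\in A(m)$. By Lemma~\ref{lem_type}, $a$ is an interior point of a panel of
$S$, so it lies in a wall direction of $F_0$. Let $F_0,F_+,F_-$ be a
corresponding triangle. The sphere $\geo F_+$ is an apartment. So the panel of
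$a$ lies in two chambers $D^\pm\subset S$ and in a third chamber
$D'\subset\geo F_+$. By (L) and (F2), these span three pairwise opposite
hemispheres $\tau^\pm,\tau'$ in $\Susp(a,m)$, with a common boundary $\sigma$.

The map $R_{D^+}$ sends the panel of $m$ into the mirror through $a$. So the
geodesics from $a$ to points of this panel other than $m$ start in the panel of
$a$. Hence $\sigma$ contains the panel of $m$, and $\Delta_1,\Delta_2$ span
hemispheres $\tau_1,\tau_2$ bounded by $\sigma$.

If a hemisphere bounded by $\sigma$ makes an angle $\alpha$ with $\tau^\pm$, then
$R_{D^\pm}$ sends its center to a vector of norm $|\cos\alpha|$. So it is equal or
opposite to $\tau^\pm$. It follows that at least two of $\tau^+,\tau^-,\tau'$ are
opposite to $\tau_1$. One of these differs from $\tau_2$, and its union with
$\tau_1$ is the required sphere.
\end{proof}

\begin{prop}\label{prop_open}
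If $W$ is irreducible, then the interior of every chamber is open in $Z$.
\end{prop}

\begin{proof}
Suppose that an interior point $\xi$ of a chamber is a Tits limit of points
outside that chamber. We will produce a lune and then make it branch along a
non-convex set.

Let $\eta\in A(\xi)$ lie in the chamber $D\subset S$. Points near $\xi$ are
regular, and by Lemma~\ref{lem_type} their chambers contain antipodes of $\eta$
near $\xi$. So there is an antipode $\xi'\neq\xi$ of $\eta$ with
$|\xi,\xi'|<2|\eta,\partial D|$. Take geodesics from $\eta$ to $\xi$ and to $\xi'$
with the same generic initial direction. By Lemma~\ref{lem_apt} they separate at
an interior point $q$ of a panel, and continue into different chambers $\Delta$
and $\Delta'$.

Let $q'$ be the point opposite to $q$ in the apartment $\Susp(\eta,\xi)$. In
$\Susp(q,q')$ the chambers $\Delta,\Delta'$ span hemispheres $\tau,\tau'$ with a
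common boundary $\sigma$, and $\xi\in\tau$. If they were opposite, triangle
comparison at $q$ would give $|\xi,\xi'|\geq2|\eta,\partial D|$. So they bound a
lune of some angle $\theta\in(0,\pi)$. It is swept out by hemispheres $\tau_t$,
$0\leq t\leq\theta$, with $\tau_0=\tau$.

The map $R_D$ is $1$-Lipschitz and isometric on $\sigma$. So it maps each $\tau_t$
isometrically onto a hemisphere bounded by $R_D(\sigma)$. By continuity this is
always $R_D(\tau)$, which contains $-\eta$. Hence every $\tau_t$ lies in an
apartment through $\eta$, and is a union of chambers.

Since $W$ is irreducible, some mirror is neither equal nor perpendicular to that
of $R_D(\sigma)$. Choose a generic point $p\in\sigma$, and let
$\alpha_t:[0,\pi]\to\tau_t$ be the geodesic from $p$ through the center of
$\tau_t$. Then $R_D\circ\alpha_0$ crosses this mirror in the interior of a panel,
at a time $\ell\neq\pi/2$. Reversing the geodesics if necessary, we have
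$\pi/2<\ell<\pi$. Outside a finite set of times $s$, which is independent of $t$,
the point $\alpha_t(s)$ is regular.

By Lemma~\ref{lem_thick} there is a geodesic $\alpha'_0$ of length $\pi$ which
coincides with $\alpha_0$ exactly up to time $\ell$. Call its endpoint $p'$. By
(L), an initial segment of $\alpha_t$ extends to a geodesic $\alpha'_t$ from $p$ to
$p'$. By (F2), the families $(\alpha_t)$ and $(\alpha'_t)$ sweep out two
$2$-dimensional lunes of angle $\theta$. Their intersection is a closed convex set
of the form
\[\{\alpha_t(s):0\leq t\leq\theta,\ 0\leq s\leq f(t)\},\]
with $f>0$ and $f(0)=\ell$.

The geodesics $\alpha_t$ and $\alpha'_t$ cannot separate at a regular point.
Indeed, inside the chamber of such a point the identity
$\cos|p',\alpha_t(s)|=-\cos s$ persists by (L), so $\alpha_t$ continues towards
$p'$. Thus $f$ takes only finitely many values. Convexity gives
$\liminf_{t\to0}f(t)\geq\ell$, and closedness gives
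$\limsup_{t\to0}f(t)\leq\ell$. So $f(t)=\ell$ for small $t$. But since
$\ell>\pi/2$, the midpoint of $\alpha_0(\ell)$ and $\alpha_t(\ell)$ has distance
greater than $\ell$ from $p$. This contradicts convexity.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm_A}]
By Proposition~\ref{prop_red} we may assume that $W$ is irreducible. Let $z\in Z$.
By Proposition~\ref{prop_open}, a geodesic from an interior point of a chamber to
$z$ starts in that chamber. So the linear function in (L) always has norm exactly
$1$.

Given $z'\in Z$, choose an apartment containing $z'$ and a chamber $D\subset S$,
and identify it with $S$ by $R_D$. The unit vectors representing $\cos|z,\cdot|$
on adjacent chambers are equal or mirror images. So all of them belong to the
orbit $\delta(z)$. Hence $|z,z'|$ is one of the finitely many distances between
points of $\delta(z)$ and points of $\delta(z')$.

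In particular, $\delta:Z\to S/W$ has discrete fibers. By Hurewicz's theorem,
compact subsets of $Z$ have topological dimension at most $n-1$. Therefore $Z$
has geometric dimension $n-1$ \cite{Kl}. By Corollary~\ref{cor_linear}, some
point of $Z$ has a neighborhood isometric to an open subset of the round
$(n-1)$-sphere. Since every geodesic of $X$ lies in an $n$-flat, these two
properties imply that $Z$ is a spherical building \cite[Theorem~3.2]{St1}.

If $Z$ is a spherical join, then $X$ splits \cite[Proposition~2.3.7]{KL}.
Otherwise $Z$ is a connected thick irreducible building. A locally compact,
geodesically complete CAT(0) space with such a Tits boundary is a symmetric space
or a Euclidean building \cite[Main Theorem]{Le}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor_B}, \ref{cor_C} and~\ref{cor_D}]
Take $\Ga=\Isom(X)$. If the action is cocompact, it has full limit set and every
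ultralimit of $X$ is isometric to $X$. A flat $(n+1)$-dimensional half-space then
yields an $(n+1)$-flat. So flats of maximal dimension are Morse, and
Corollary~\ref{cor_B} follows. A periodic flat lies in a bounded neighborhood of
an orbit, which gives Corollary~\ref{cor_C}.

The proof of Lemma~\ref{lem_rec} does not use the rank of $X$. Applied to a Morse
flat of dimension $m=m(X)$, it gives a line whose parallel set is the product of
an $m$-flat and a compact set. This line lies in no $(m+1)$-flat, so
$r(X)\leq m$. In case of equality Theorem~\ref{thm_A} applies. Conversely, in a
symmetric space or a Euclidean building every geodesic lies in a flat of maximal
dimension, so $m(X)\leq r(X)$.
\end{proof}

\begin{thebibliography}{BaBu}

\bibitem[AB]{AB} P.~Abramenko and K.~S.~Brown, \emph{Buildings}, Grad. Texts in
Math. 248, Springer, 2008.

\bibitem[AK]{AK} R.~D.~Anderson and V.~L.~Klee, \emph{Convex functions and upper
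semi-continuous collections}, Duke Math. J. 19 (1952).

\bibitem[Ba]{Ba} W.~Ballmann, \emph{Nonpositively curved manifolds of higher
rank}, Ann. of Math. 122 (1985).

\bibitem[BB1]{BB1} W.~Ballmann and M.~Brin, \emph{Orbihedra of nonpositive
curvature}, Publ. Math. IH\'ES 82 (1995).

\bibitem[BB2]{BB2} W.~Ballmann and M.~Brin, \emph{Rank rigidity of Euclidean
polyhedra}, Amer. J. Math. 122 (2000).

\bibitem[BBE]{BBE} W.~Ballmann, M.~Brin and P.~Eberlein, \emph{Structure of
manifolds of nonpositive curvature I}, Ann. of Math. 122 (1985).

\bibitem[BaBu]{BaBu} W.~Ballmann and S.~Buyalo, \emph{Periodic rank one geodesics
in Hadamard spaces}, Contemp. Math. 469 (2008).

\bibitem[BMS]{BMS} H.~Bennett, C.~Mooney and R.~Spatzier, \emph{Affine maps
between CAT(0) spaces}, Geom. Dedicata 180 (2016).

\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive
curvature}, Springer, 1999.

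\bibitem[BS]{BS} K.~Burns and R.~Spatzier, \emph{Manifolds of nonpositive
curvature and their buildings}, Publ. Math. IH\'ES 65 (1987).

\bibitem[CS]{CS} P.-E.~Caprace and M.~Sageev, \emph{Rank rigidity for CAT(0) cube
complexes}, Geom. Funct. Anal. 21 (2011).

\bibitem[EH]{EH} P.~Eberlein and J.~Heber, \emph{A differential geometric
characterization of symmetric spaces of higher rank}, Publ. Math. IH\'ES 71
(1990).

\bibitem[Fe]{Fe} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[GS]{GS} D.~Guralnik and E.~Swenson, \emph{A `transversal' for minimal
invariant sets in the boundary of a CAT(0) group}, Trans. Amer. Math. Soc. 365
(2013).

\bibitem[HKS]{HKS} J.~Huang, B.~Kleiner and S.~Stadler, \emph{Morse quasiflats I},
arXiv:1911.04656.

\bibitem[Kl]{Kl} B.~Kleiner, \emph{The local structure of length spaces with
curvature bounded above}, Math. Z. 231 (1999).

\bibitem[KL]{KL} B.~Kleiner and B.~Leeb, \emph{Rigidity of quasi-isometries for
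symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997).

\bibitem[Le]{Le} B.~Leeb, \emph{A characterization of irreducible symmetric spaces
and Euclidean buildings of higher rank by their asymptotic geometry}, Bonner Math.
Schriften 326 (2000).

\bibitem[Ly]{Ly} A.~Lytchak, \emph{Rigidity of spherical buildings and joins},
Geom. Funct. Anal. 15 (2005).

\bibitem[OR]{OR} P.~Ontaneda and R.~Ricks, \emph{Intrinsic rank in CAT(0) spaces},
arXiv:2205.04377.

\bibitem[PS]{PS} P.~Papasoglu and E.~Swenson, \emph{Boundaries and JSJ
decompositions of CAT(0)-groups}, Geom. Funct. Anal. 19 (2009).

\bibitem[Re]{Re} Yu.~G.~Reshetnyak, \emph{Liouville's conformal mapping theorem
under minimal regularity hypotheses}, Sibirsk. Mat. Zh. 8 (1967).

\bibitem[Ro]{Ro} R.~T.~Rockafellar, \emph{Convex analysis}, Princeton Univ. Press,
1970.

\bibitem[St1]{St1} S.~Stadler, \emph{CAT(0) spaces of higher rank I},
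arXiv:2212.07082.

\bibitem[St2]{St2} S.~Stadler, \emph{CAT(0) spaces of higher rank II}, Invent.
Math. (2024), 709--743; arXiv:2212.07092.

\bibitem[St3]{St3} S.~Stadler, \emph{Rank rigidity for CAT(0) spaces without
3-flats}, arXiv:2212.07100.

\end{thebibliography}

\end{document}
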